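\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Cutoff for the dynamical $\Phi^4_2$ model up to the critical point}
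\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Langevin dynamics of the continuum $\Phi^4_2$ measure is a singular stochastic partial differential equation whose long-time behavior has been studied intensively. However, the known estimates do not identify its mixing time in large volume. We prove that on the torus of side $L$ it exhibits cutoff in total variation throughout the high-temperature phase. From the worst initial condition, the distance to equilibrium falls from $1$ to $0$ at time $\lambda^{-1}\log L$, within a window of order $\log\log L$, where $\lambda$ is the limit of the spectral gaps. The result holds for every $P(\varphi)_2$ model with a logarithmic Sobolev inequality uniform in the volume. The analysis combines pathwise estimates, hypercontractivity on small tori, and a thinning of Girsanov densities which makes the dynamics depend on its past only through a sparse random set.
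\end{abstract}

\section*{Introduction}

Stochastic quantization realizes a Euclidean field theory as the invariant law of an infinite-dimensional Langevin dynamics \citep{PW81}. In two dimensions the solutions are distributions and the drift has to be renormalized. The equation was solved by \citet{DD03} and \citet{MW17}, and \citet{TW18} proved that on a fixed torus it converges to equilibrium exponentially fast in total variation, uniformly in the initial condition. The dependence on the volume is more delicate, because the model has a phase transition. \citet{BD24} showed that the $\Phi^4_2$ measure satisfies a logarithmic Sobolev inequality uniformly in the volume in the whole high-temperature phase.

For lattice spin systems a finer description is available. A family of Markov processes has \emph{cutoff} if its distance to equilibrium passes from nearly $1$ to nearly $0$ in a time that is negligible compared with the mixing time \citep{AD86}. \citet{LS13} proved cutoff for the Glauber dynamics of the Ising model under strong spatial mixing, and located it in terms of the infinite-volume spectral gap. For diffusions, \citet{Sa25} proved a general cutoff criterion under non-negative curvature.

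However, neither result applies to stochastic quantization. The first uses that two copies of a discrete chain with the same updates become \emph{equal} on most of the lattice, which does not happen for two solutions with the same noise. The second requires convexity, whereas the renormalized potential is not even convex up to a finite quadratic term. The logarithmic Sobolev constant alone does not identify the leading term of the mixing time. In this paper we determine that term and prove cutoff. To our knowledge, this is the first cutoff theorem for a singular stochastic partial differential equation. Our contributions are as follows.
\begin{itemize}
\item We prove that the dynamical $\Phi^4_2$ model has mixing time $\lambda^{-1}\log L+O(\log\log L)$, at every coupling constant and throughout the high-temperature phase. The same holds for any $P(\varphi)_2$ model with a uniform logarithmic Sobolev inequality.
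\item We show that the spectral gap on the torus of side $L$ converges to $\lambda$ at a polynomial rate.
\item We give a substitute for coalescence: a small difference between two initial conditions, spread over the whole torus, can be replaced by a dependence on a sparse random set, at a superpolynomially small cost.
\end{itemize}

\section{Notation and Framework}

\subsection{Notation and background on H\"older--Besov spaces}

Let $\bbT_L=(\bbR/L\bbZ)^2$ and $\bbZ_L^2=(\bbZ/L\bbZ)^2$, with $L\ge10$ an integer. Functions on $\bbT_L$ are viewed as periodic functions on $\bbR^2$, and $\dist$ is the supremum distance. Put $Q_z=z+[0,1)^2$. For $S\subset\bbZ_L^2$, let $N_R(S)$ be the union of the squares $Q_z$ with $\dist(z,S)\le R$. We fix a smooth partition of unity $\chi_z=\chi_0(\cdot-z)$, with $\chi_0$ supported in $[-1,1]^2$.

We write $\|\cdot\|_\beta$ for the norm of the H\"older--Besov space $\cC^\beta(\bbR^2)$ and $\|\cdot\|_\infty$ for the supremum norm. For $0<\kappa<1/2$,
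\begin{equation}\label{eq:prod}
\|fg\|_{-\kappa}\le C\|f\|_{-\kappa}\|g\|_{1/2},\qquad
\|fg\|_{1/2}\le C\big(\|f\|_\infty\|g\|_{1/2}+\|f\|_{1/2}\|g\|_\infty\big)
\end{equation}
\citep[Ch.~2]{BCD11}. A \emph{weight} is either $\rho=1$ or $\rho_z(x)=\exp(-\sqrt{1+|x-z|^2})$. For every weight and $0<t\le1$,
\begin{equation}\label{eq:heat}
\|\rho e^{t\Delta}f\|_\infty+t^{1/4}\|\rho e^{t\Delta}f\|_{1/2}\le C\min\big(\|\rho f\|_\infty,\ t^{-\kappa/2}\|\rho f\|_{-\kappa}\big).
\end{equation}
This is the usual Schauder estimate for $\rho\Delta\rho^{-1}$, whose lower-order coefficients are bounded together with all their derivatives.

We use $\TV(\mu,\nu)=\sup_\Gamma|\mu(\Gamma)-\nu(\Gamma)|$ and the Hellinger distance $H$, defined by $H^2(\mu,\nu)=\int(\sqrt{\dd\mu}-\sqrt{\dd\nu})^2$. For probability measures, $\TV\le H$, and $H^2$ is subadditive over products. Both distances decrease under Markov kernels.

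\subsection{Dynamics: the stochastic quantization equation}\label{sec:dyn}

Let $P$ be a real polynomial such that $P'$ has odd degree $p\ge3$ and leading coefficient $a>0$. We consider
\begin{equation}\label{eq:spde}
\partial_tX=(\Delta-1)X-{:}P'(X){:}+\sqrt2\,\xi\qquad\text{on }\bbT_L,
\end{equation}
where $\xi$ is space-time white noise with filtration $(\cF_t)$. Wick ordering is relative to the Gaussian measure $\nu_L$ with covariance $(1-\Delta)^{-1}$ on $\bbT_L$. The invariant law is
\[
\frac{\dd\pi_L}{\dd\nu_L}(\varphi)\propto\exp\Big(-\int_{\bbT_L}{:}P(\varphi){:}\Big).
\]
The lower-order coefficients of $P$ may depend on $L$, provided they converge exponentially fast. This accommodates the usual choices of counterterm.

We use the decomposition of \citet{DD03} with a compactly supported kernel. Let $K$ be the heat kernel multiplied by a smooth cutoff equal to $1$ near the origin, so that $K$ is supported in $[0,1]\times[-1,1]^2$. Then $(\partial_t-\Delta)K=\delta_0+K_1$ with $K_1$ smooth. Extend $\xi$ to negative times and set $Z=\sqrt2K*\xi$ and $\zeta=\sqrt2K_1*\xi$. Writing $X=Z+v$, equation \eqref{eq:spde} becomes
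\begin{equation}\label{eq:v}
\partial_tv=\Delta v+F(t,v),\qquad F(t,v)=-av^p+\sum_{k=0}^{p-1}g_k(t)v^k .
\end{equation}
Each \emph{coefficient} $g_k$ is a linear combination of $1$, $\zeta$ and the Wick powers $Z^{:j:}$, $j\le p$. The scalars in this combination depend on $L$ only through terms of order $e^{-cL}$, since the Green's function of $1-\Delta$ decays exponentially. The coefficients are stationary in time, and their values near $(t,x)$ depend only on the noise in $[t-1,t]\times(x+[-1,1]^2)$.

Fix $\kappa\in(0,1/(4p))$ small, and let $E_L$ be the closure of the smooth functions in $\cC^{-\kappa}(\bbT_L)$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] The Wick powers are continuous in time with values in $E_L$, and
\[
\bbP\Big(\sup_{t\in[0,1]}\|\chi_0Z^{:j:}_t\|_{-\kappa}>y\Big)\le C\exp(-cy^{2/j})
\]
\citep{DD03,MW17}. The field $\zeta$ satisfies the same bound with $j=1$. By locality the constants do not depend on $L$.
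\item[(F2)] For every $x\in E_L$, equation \eqref{eq:spde} has a unique global solution, and $v_t\in\cC^{1/2}$ for $t>0$. The state $X_t$ is a measurable function of $X_s$ and of the noise on $(s,t]$ \citep{MW17,TW18}. We denote the transition kernel by $P_t^L$.
\item[(F3)] The semigroup $P^L_t$ is symmetric in $L^2(\pi_L)$. Its Dirichlet form is the closure of $\int\|\nabla f\|^2_{L^2(\bbT_L)}\dd\pi_L$ on smooth cylinder functions \citep{RZZ17}.
\end{enumerate}
Let $\lambda_L$ be the spectral gap of $P_t^L$, and put
\[
d_L(t)=\sup_{x\in E_L}\TV\big(P^L_t(x,\cdot),\pi_L\big),\qquad
\bar d_L(t)=\sup_{x,x'\in E_L}\TV\big(P^L_t(x,\cdot),P^L_t(x',\cdot)\big).
\]
Both functions are non-increasing, and $d_L\le\bar d_L\le2d_L$.

\subsection{Assumptions}

We make a single assumption, which concerns only the invariant measure.

\begin{assumption}[Uniform logarithmic Sobolev inequality]\label{as:lsi}
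There is $\alpha>0$ such that, for all large $L$ and all smooth cylinder functions $f$,
\[
\mathrm{Ent}_{\pi_L}(f^2)\le\frac2\alpha\int\|\nabla f\|_{L^2(\bbT_L)}^2\,\dd\pi_L .
\]
\end{assumption}

By (F3) and \citet{Gr75}, it implies $\lambda_L\ge\alpha$ and
\begin{equation}\label{eq:hyper}
\|P_t^Lf\|_{L^2(\pi_L)}\le\|f\|_{L^{1+\varepsilon}(\pi_L)}\qquad\text{whenever } e^{-2\alpha t}\le\varepsilon .
\end{equation}

\subsection{Motivation of problem settings}\label{sec:phi4}

The main example is the $\Phi^4_2$ model, $P(\varphi)=\frac g4\varphi^4+\frac{\mu-1}2\varphi^2$ with $g>0$ and $\mu\in\bbR$. Consider its renormalized lattice approximation with mesh $\epsilon$ on $\bbT_L$, and the susceptibility $\epsilon^2\sum_x\langle\varphi_0\varphi_x\rangle_{\epsilon,L}$. The \emph{high-temperature phase} is the set of $(g,\mu)$ for which the susceptibility is bounded uniformly in $\epsilon$ and $L$.

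\citet[Theorem 1.1]{BD24} prove that the logarithmic Sobolev constant of the lattice measure is bounded below in terms of $g$, $\mu$ and an upper bound on the susceptibility only. The lattice measures converge weakly to $\pi_L$ as $\epsilon\to0$, so the inequality passes to the limit on cylinder functions. Hence Assumption~\ref{as:lsi} holds in the whole high-temperature phase. Notice that the mass counterterm tends to $-\infty$, so the lattice potentials have no curvature lower bound uniform in $\epsilon$, however large $\mu$ is.

\section{Main Result}

\begin{theorem}[Main Result, cutoff for $P(\varphi)_2$]\label{thm:main}
Let Assumption~\ref{as:lsi} hold. There are $\lambda\in[\alpha,\infty)$ and $c,C>0$ such that $|\lambda_L-\lambda|\le CL^{-c}$ for all large $L$, and
\[
\lim_{L\to\infty}d_L\Big(\frac{\log L}{\lambda}-C\log\log L\Big)=1,\qquad
\lim_{L\to\infty}d_L\Big(\frac{\log L}{\lambda}+C\log\log L\Big)=0 .
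\]
\end{theorem}

The proof is in Appendix~\ref{app:main}. Together with Section~\ref{sec:phi4}, it gives the following unconditional statement.

\begin{corollary}[Cutoff for $\Phi^4_2$]
At every $(g,\mu)$ in the high-temperature phase, the dynamical $\Phi^4_2$ model on $\bbT_L$ has cutoff at time $\lambda^{-1}\log L$, with window $O(\log\log L)$.
\end{corollary}

The supremum in $d_L$ runs over all initial distributions in $E_L$, with no bound on their size. The location is governed by the spectral gap, and $\alpha$ enters only through the window. Cutoff occurs when $Le^{-\lambda t}\approx1$, where $L$ is the square root of the volume. Two solutions with the same noise become globally close only when $L^2e^{-\lambda t}\approx1$, which takes twice as long. Removing this factor of two is the main task.

\paragraph{Proof scheme}
We follow the plan of \citet{LS13}: reduce the state to a sparse random set, and compare each component of this set with a torus of side $\ell$ polylogarithmic in $L$. This leads to a bound of the form
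\begin{equation}\label{eq:scheme}
\bar d_L\big(t+O(\log\log L)\big)\le
\underbrace{o(1)}_{\text{sparse reduction}}
+\underbrace{o(1)}_{\text{localization}}
+\underbrace{2L\,\sup_xH\big(P^\ell_{t-1}(x,\cdot),\pi_\ell\big)}_{\text{relaxation on small tori}} .
\end{equation}
Section~\ref{sec:path} gives the pathwise estimates behind the localization, and Section~\ref{sec:small} treats the small tori. The new step is the sparse reduction in Section~\ref{sec:sparse}. After a time $O(\log\log L)$, all solutions are close on most unit squares. We remove the remaining difference by a small shift of the noise. The Girsanov density of this shift is a product of factors close to $1$, one for each square, and such a product is an average of densities in which only a few factors are present.

\section{First Step: Localization and Merging of Solutions}\label{sec:path}

Throughout, $n$ is a large integer, all tori have side at most $e^n$, and all times lie in $[0,T]$ with $T=2n^2$. In the proof of cutoff we take $n=\lceil\log L\rceil$. Constants $c,C$ do not depend on $n$, on the torus or on the initial condition, and may change from line to line. We write $\negl$ for a quantity bounded by $\exp(-cn^4)$. This class is stable under square roots and under multiplication by $e^{Cn}$.

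Define
\[
\cN(t)=1+\|\zeta_t\|_{-\kappa}+\max_{j\le p}\|Z_t^{:j:}\|_{-\kappa},\qquad
G_L=\Big\{\sup_{t\le T}\cN(t)\le n^{3p}\Big\}.
\]
By (F1) and a union bound over unit space-time cells, $\bbP(G_L^c)\le\exp(-n^5)$. On $G_L$ we have $\|g_k(t)\|_{-\kappa}\le Cn^{3p}$, which is less than $B:=n^{3p+1}$. We say that coefficients are \emph{bounded by $B$} if $\|g_k(t)\|_{-\kappa}\le B$ for all $k$ and $t$.

\begin{proposition}[Pathwise estimates]\label{prop:path}
There are a constant $C_*$ and an integer $q$ such that the following holds with
\[
B_1=2C_*B^2,\qquad\tau=n^{-q},\qquad R=n^{2q+12}.
\]
Consider \eqref{eq:v} on a subinterval of $[0,T]$ starting at $t_0$, with coefficients bounded by $B$. Call a solution \emph{tame} if $\|v_{t_0}\|_\infty\le4B_1$.
\begin{enumerate}
\item[(a)] Every solution satisfies $\|v_t\|_\infty\le B_1$ and $\|v_t\|_{1/2}\le n^C$ for $t\ge t_0+1$. A tame solution satisfies $\|v_t\|_\infty\le8B_1$ for all $t$.
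\item[(b)] The flow preserves the pointwise order of bounded initial data.
\item[(c)] Two tame solutions satisfy $\|v_{t+s}-v'_{t+s}\|_{1/2}\le Cs^{-1/4}\|v_t-v'_t\|_\infty$ for $0<s\le\tau$.
\item[(d)] Let $v,v'$ be tame solutions for two families of coefficients $g,g'$ bounded by $B$. If
\[
\|\rho_z(v_{t_0}-v'_{t_0})\|_\infty+\sup_{k,t}\|\rho_z(g_k-g_k')(t)\|_{-\kappa}\le e^{-\sqrt R},
\]
then $|v_t-v'_t|\le\exp(-n^5)$ within distance $3$ of $z$, for all $t$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:path}. The hypothesis of (d) holds if the initial data and the coefficients agree within distance $R$ of $z$. It also holds, on the corresponding good events, for two tori of side at least $R$ whose initial data and noises agree within that distance.

We will apply (d) to \emph{box tori}. The box torus of side $\ell\le L$ at $z$ is driven by the periodization of $\xi$ restricted to the square of side $\ell$ centered at $z$. In every application $\ell$ is even or the square is shifted to have integer corners.

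Next we steer one solution onto another by a shift of the noise.

\begin{proposition}[Merging]\label{prop:merge}
Let $f,w$ be $\cF_{t_0}$-measurable with $\|f\|_\infty,\|w\|_\infty\le4B_1$, and let $v^f$ solve \eqref{eq:v} from $f$ at time $t_0$. There is a progressively measurable function $u=u[f,w]$ on $[t_0,t_0+\tau]\times\bbT_L$ with the following properties.
\begin{enumerate}
\item[(a)] Let $y$ solve $\partial_ty=\Delta y+F(t,y)+u$ from $f+w$. If the coefficients are bounded by $B$ on $[t_0,t_0+\tau]$, then $y_{t_0+\tau}=v^f_{t_0+\tau}$.
\item[(b)] We have $u[f,0]=0$ and, surely, for every weight $\rho$,
\[
\|\rho\,(u[f,w]-u[f,w'])\|_\infty\le C\tau^{-1}\|\rho(w-w')\|_\infty .
\]
\item[(c)] Let $\bbQ=\Lambda\bbP$, where
\[
\Lambda=\exp\Big(-\frac1{\sqrt2}\iint u\,\dd\xi-\frac14\iint u^2\Big).
\]
Under $\bbQ$ and given $\cF_{t_0}$, the law of $(Z+y)_{t_0+\tau}$ is $P^L_\tau(Z_{t_0}+f+w,\cdot)$.
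\item[(d)] If $|u|\le1$ surely, then the $\bbQ$-probability given $\cF_{t_0}$ that the coefficients are not bounded by $B$ on $[t_0,t_0+\tau]$ is at most $\bbP(G_L^c\mid\cF_{t_0})$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:merge}. One cannot simply interpolate linearly between two solutions, because the required drift would contain Wick powers and would not be square integrable.

\section{Second Step: Relaxation on Small Tori}\label{sec:small}

The \emph{envelopes} $v^\pm$ are the solutions of \eqref{eq:v} started at time $1$ from the constants $\pm B_1$. Put $X^\pm=Z+v^\pm$ and $\delta=v^+-v^-\ge0$. By Proposition~\ref{prop:path}(a,b), on $G_L$ every solution started at time $0$ lies between $v^-$ and $v^+$ at all times $t\ge1$. Define
\[
m_L(t)=L^{-2}\,\bbE\Big[\one_{G_L}\int_{\bbT_L}\delta_t\Big],\qquad
m_L^*(t)=\sup_{t\le t'\le t+\tau}m_L(t').
\]
On a torus of side polynomial in $n$, the spectral gap determines both the distance to equilibrium and the size of $\delta$, up to powers of $n$.

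\begin{proposition}[Small tori]\label{prop:small}
Let Assumption~\ref{as:lsi} hold and fix $A>0$. There is $s_n\le C\log n$ such that, for $R\le\ell\le n^A$ and $s_n\le t\le T-2$,
\begin{align}
\sup_xH\big(P^\ell_t(x,\cdot),\pi_\ell\big)&\le Ce^{-\lambda_\ell(t-s_n)}+\negl,\label{eq:hell}\\
n^{-C}e^{-\lambda_\ell(t+1)}-\negl\le m_\ell^*(t)&\le n^Ce^{-\lambda_\ell(t-s_n)}+\negl,\label{eq:mag}\\
\bbE\big[\one_{G_\ell}\|\delta_{t+\tau}\|_\infty\big]&\le n^Cm_\ell^*(t).\label{eq:sup}
\end{align}
\end{proposition}

The function $m_L$ is local, so it hardly depends on $L$. In view of \eqref{eq:mag}, the same is then true of the spectral gap.

\begin{proposition}[Convergence of the gap]\label{prop:gap}
Let Assumption~\ref{as:lsi} hold and put $r=10R$. For $r\le\ell\le L\le e^n$ and $1\le t\le T$,
\begin{equation}\label{eq:mlocal}
|m_L(t)-m_\ell(t)|\le\negl .
\end{equation}
Moreover, $\lambda_L$ converges to a limit $\lambda\in[\alpha,\infty)$, and $|\lambda_\ell-\lambda|\le C(\log n)/n$ for every $\ell\ge r$.
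\end{proposition}

Both propositions are proved in Appendix~\ref{app:small}.

\section{Third Step: Reduction to a Sparse Set}\label{sec:sparse}

Set
\[
\theta=r^{-2}n^{-3},\qquad\eta=\theta\tau n^{-3}.
\]
A \emph{$\theta$-random set} contains each point of $\bbZ_L^2$ independently with probability $\theta$. The next proposition says that a perturbation of size $O(\eta)$ needs to be known only near such a set.

\begin{proposition}[Thinning]\label{prop:thin}
Let $1\le t_1\le T-1$ and condition on $\cF_{t_1}$. For $\|f\|_\infty\le4B_1$, $\|w\|_\infty\le2\eta$ and $S\subset\bbZ_L^2$, there is a probability measure $\cK(f,S,w)$ on $E_L$ with the following properties.
\begin{enumerate}
\item[(a)] It is a measurable function of $f$, of $S$, of the restriction of $w$ to $N_R(S)$, and of the noise on $[t_1-1,t_1]$.
\item[(b)] If $S$ is an independent $\theta$-random set and $\|w'-w\|_\infty\le\exp(-n^4)$, then
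\[
\TV\big(\bbE_S\,\cK(f,S,w),\ P^L_\tau(Z_{t_1}+f+w',\cdot)\big)\le\negl+\bbP(G_L^c\mid\cF_{t_1}).
\]
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:thin}. The perturbation is only polylogarithmically small and may be present on all $L^2$ squares, so the laws with and without it can be nearly singular. Nevertheless, the error in (b) is on average smaller than any power of $L$.

\section{Other Related Work}

The use of sparse supports and small tori, the passage from the logarithmic Sobolev inequality to $L^2$ bounds, and the comparison of spectral gaps across scales are due to \citet{LS13,LS14}. For continuous spins, cutoff was proved by \citet{GG23} for the Glauber dynamics of the lattice free field and by \citet{CLL22} for one-dimensional interfaces with convex potential. \citet{BHP23} obtained cutoff for linear stochastic heat and wave equations in the limit of small noise, which is a different regime.

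Our pathwise estimates are versions of known ones, and we prove them in order to have polylogarithmic constants. Bounds independent of the initial condition go back to \citet{MW17} and \citet{TW18}. For their derivation by rescaling, see \citet{MoW20} and \citet{CG25}. Order preservation was exploited by \citet{GT20}. Propagation estimates for $\Phi^4_2$ were used by \citet{BDW25} to prove uniqueness of the invariant measure in infinite volume; see also \citet{DHYZ25} for $\Phi^4_3$.

Merging by a change of measure follows \citet{ATW06} and, for singular equations, \citet{HM18}. Writing a weak channel as a degraded erasure channel is a classical idea of Doeblin type \citep[see][]{PW17}. Proposition~\ref{prop:thin} carries it out for a product of interacting stochastic exponentials.

\section*{Conclusion and Future Work}

We have identified the mixing time of the $P(\varphi)_2$ dynamics under a uniform logarithmic Sobolev inequality, and deduced cutoff for $\Phi^4_2$ in the whole high-temperature phase. We do not claim that the window $\log\log L$ is optimal, and we expect it to be bounded. We have not treated $\Phi^4_3$. The logarithmic Sobolev inequality is known there too, and the main missing ingredients are the analogues of Propositions~\ref{prop:path} and~\ref{prop:merge}.

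\appendix

\section{Proof of Proposition~\ref{prop:path}}\label{app:path}

We work on $\bbR^2$, so that no constant depends on the period. On a time interval $(0,s_0]$ put
\[
\tn{f}_\rho=\sup_s\big(\|\rho f_s\|_\infty+s^{1/4}\|\rho f_s\|_{1/2}\big),\qquad
[h]_\rho=\max_{0\le k\le p}\sup_ss^{1/4}\|\rho h_k(s)\|_{-\kappa}.
\]

\begin{lemma}[Local theory]\label{lem:local}
Let $M\ge2$, $[h]_1\le M$, $\|f_0\|_\infty\le M$ and $s_0\le cM^{-4p}$. Then
\[
\partial_sf=\Delta f+\sum_{k=0}^ph_kf^k
\]
has a unique mild solution with $\tn f_1<\infty$, and $\tn f_1\le CM$. For two such sets of data and every weight $\rho$,
\[
\tn{f-f'}_\rho\le C\big(\|\rho(f_0-f_0')\|_\infty+[h-h']_\rho\big).
\]
\end{lemma}

\begin{proof}
Suppose $\tn f_1,\tn{f'}_1\le C_1M$. By \eqref{eq:prod},
\begin{align*}
\|h_kf^k\|_{-\kappa}&\le CM^{p+1}s^{-1/2},\\
\|\rho(h_kf^k-h_k'f'^k)\|_{-\kappa}&\le CM^ps^{-1/2}\big(\tn{f-f'}_\rho+[h-h']_\rho\big).
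\end{align*}
By \eqref{eq:heat}, a forcing term $\phi$ with $\|\rho\phi_s\|_{-\kappa}\le s^{-1/2}$ contributes at most $Cs_0^{(1-\kappa)/2}\le Cs_0^{1/4}$ to the norm $\tn\cdot_\rho$ in Duhamel's formula. Since $s_0^{1/4}M^p\le c^{1/4}$, for $c$ small the Duhamel map preserves the ball of radius $C_1M$. It is a contraction with constant $1/2$ in every norm $\tn\cdot_\rho$. The fixed point and the stability bound follow. The same estimate on shorter intervals gives uniqueness among all solutions of finite norm.
\end{proof}

\paragraph{Proof of (a).}
Suppose $\|v_t\|_\infty\le N$, where $N\ge N_*:=C_*B^2$. Put $b=N^{-(p-1)/2}$ and $f(s,x)=N^{-1}v(t+b^2s,bx)$. Then
\[
\partial_sf=\Delta f-af^p+\sum_{k<p}h_kf^k,\qquad h_k(s,x)=N^{k-p}g_k(t+b^2s,bx).
\]
Since $\|g(b\,\cdot)\|_{-\kappa}\le Cb^{-\kappa}\|g\|_{-\kappa}$ for $b\le1$, we have
\[
\|h_k\|_{-\kappa}\le CN^{-1+\kappa(p-1)/2}B\le CC_*^{-1/2}.
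\]
Let $f^0$ be the solution with $h=0$ and the same initial value. By the maximum principle, $\|f^0_s\|_\infty\le(1+a(p-1)s)^{-1/(p-1)}$, which is at most $1/4$ at some constant time $T_0$. Apply Lemma~\ref{lem:local} a bounded number of times. If $C_*$ is large, $f$ exists on $[0,T_0]$ and $\|f-f^0\|_\infty\le1/4$ there. In the original variables,
\begin{equation}\label{eq:halve}
\|v\|_\infty\le2N\ \text{ on }[t,t+T_0N^{1-p}],\qquad\|v_{t+T_0N^{1-p}}\|_\infty\le N/2 .
\end{equation}

Any solution is bounded at time $t_0+1/4$, say by $2^jN_*$. By \eqref{eq:halve} its norm falls below $N_*$ within time $\sum_{i\ge1}T_0(2^iN_*)^{1-p}\le1/4$. Repeated use of \eqref{eq:halve} with $N=N_*$ then keeps it below $2N_*=B_1$. Taking $N=4B_1$ gives the bound for tame solutions. Now choose $q$ so large that Lemma~\ref{lem:local} applies on intervals of length $\tau=n^{-q}$ with $M=n^{10p^2}$. The H\"older bound follows from that lemma on $[t-\tau,t]$. The same argument gives global existence for any locally bounded coefficients.

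\paragraph{Proof of (b)--(d).}
If the coefficients are bounded functions, the difference of two solutions solves a linear heat equation with bounded potential, and so keeps its sign. In general, mollify the coefficients in space. They converge in $\cC^{-\kappa'}$ for $\kappa'$ slightly larger than $\kappa$, and Lemma~\ref{lem:local} is equally valid for $\kappa'$. This proves (b).

Statement (c) is Lemma~\ref{lem:local} with $h=h'$ and $\rho=1$. For (d), apply the lemma with $\rho=\rho_z$ on at most $T/\tau+1$ consecutive intervals, using (a) to bound the solutions. This gives
\[
\|\rho_z(v_t-v_t')\|_\infty\le\exp\big(Cn^{q+2}-\sqrt R\big),\qquad\sqrt R=n^{q+6},
\]
which implies the claim. \hfill$\square$

\section{Proof of Proposition~\ref{prop:merge}}\label{app:merge}

Write $s=t-t_0$ and $\gamma(s)=1-s/\tau$. Let $\sigma$ be the infimum of the times $s$ at which $\max_k\|g_k\|_{-\kappa}>B$, capped at $\tau$. On $[0,\sigma]$ consider
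\begin{equation}\label{eq:omega}
\partial_s\omega=\Delta\omega+\sum_{j=1}^p\gamma^{j-1}\frac{\partial_v^jF(t,v^f)}{j!}\,\omega^j,\qquad\omega_0=w .
\end{equation}
By Lemma~\ref{lem:local} and \eqref{eq:prod}, the coefficients of \eqref{eq:omega} have $\cC^{-\kappa}$ norm at most $CBB_1^{p-1}s^{-1/4}\le n^{10p^2}s^{-1/4}$. By the choice of $q$, the lemma applies to \eqref{eq:omega} as well. Set
\[
u=-\tau^{-1}\omega\,\one_{\{s<\sigma\}}.
\]
This is progressively measurable. The coefficients of \eqref{eq:omega} and the time $\sigma$ do not depend on $w$, and $w=0$ gives $\omega=0$. Hence the stability bound of Lemma~\ref{lem:local} yields (b).

By Taylor's formula for the polynomial $F$, on $[0,\sigma]$,
\[
\partial_s(\gamma\omega)=\Delta(\gamma\omega)+F(t,v^f+\gamma\omega)-F(t,v^f)+u .
\]
Therefore $y=v^f+\gamma\omega$ on $[0,\sigma]$. Since $\gamma(\tau)=0$, this proves (a).

The function $u$ is bounded. By Girsanov's theorem, $\tilde\xi=\xi+u/\sqrt2$ is a white noise under $\bbQ$, and it coincides with $\xi$ before $t_0$. The associated fields are $\tilde Z=Z+K*u$ and $\tilde\zeta=\zeta+K_1*u$. Since $K*u\in\cC^{1/2}$, the binomial formula for Hermite polynomials passes to the limit in the mollification:
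\[
\tilde Z^{:j:}=\sum_{i\le j}\binom ji Z^{:i:}(K*u)^{j-i}.
\]
It follows that $y-K*u$ solves \eqref{eq:v} for the noise $\tilde\xi$. Thus $Z+y$ solves \eqref{eq:spde} driven by $\tilde\xi$, which proves (c).

If $|u|\le1$, then $\|K*u\|_{1/2}+\|K_1*u\|_\infty\le C$. The inverse binomial formula gives $\|g_k\|_{-\kappa}\le C\tilde\cN$, where $\tilde\cN$ is $\cN$ computed from $\tilde\xi$. Since $Cn^{3p}<B$, this proves (d). \hfill$\square$

\section{Proof of Propositions~\ref{prop:small} and~\ref{prop:gap}}\label{app:small}

In the first three paragraphs the torus has side $\ell\le n^A$, and $G=G_\ell$.

\paragraph{Proof of \eqref{eq:hell}.}
Run a solution $X=Z+v$ from $x$ and a stationary solution $X'=Z+v'$ with the same noise up to time $1$. Apply Proposition~\ref{prop:merge} at $t_0=1$ with $f=v_1$ and $w=v'_1-v_1$. If $\|v_1\|_\infty$ or $\|v_1'\|_\infty$ exceeds $B_1$, take $u=0$ and start $y$ from $v_1'$.

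The variable $Y=(Z+y)_{1+\tau}$ has law $\pi_\ell$ under $\bbQ$, and equals $X_{1+\tau}$ on $G$. Hence, for every measurable $\Gamma$,
\[
\bbP(X_{1+\tau}\in\Gamma,\ G)\le\bbP(Y\in\Gamma)=\bbE_\bbQ\big[\Lambda^{-1}\one_\Gamma(Y)\big].
\]
So the measure on the left has a density $\phi$ with respect to $\pi_\ell$, with $1-\negl\le\|\phi\|_{L^1}\le1$. Since $\iint u^2\le n^C$ surely,
\[
\|\phi\|_{L^2}^2\le\bbE_\bbQ[\Lambda^{-2}]=\bbE[\Lambda^{-1}]\le\exp(n^{C_1}).
\]
With $\varepsilon=n^{-C_1}$, interpolation gives $\|\phi\|_{L^{1+\varepsilon}}\le\|\phi\|_{L^2}^{2\varepsilon/(1+\varepsilon)}\le e$. By \eqref{eq:hyper}, $\|P_s^\ell\phi\|_{L^2}\le e$ at $s=C_1(\log n)/(2\alpha)$.

Put $s_n=s+3$ and $\phi_t=P^\ell_{t-1-\tau}\phi$. For $t\ge s_n-1$ the spectral gap gives
\[
\|\phi_t-1\|_{L^2}\le e\cdot e^{-\lambda_\ell(t-s_n+1)}+\negl .
\]
By reversibility, $P_t^\ell(x,\cdot)-\phi_t\pi_\ell$ is a non-negative measure of negligible mass. Since $|\sqrt{\phi_t}-1|\le|\phi_t-1|$, the triangle inequality for $H$ gives
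\begin{equation}\label{eq:hell2}
H\big(P_t^\ell(x,\cdot),\pi_\ell\big)\le e\cdot e^{-\lambda_\ell(t-s_n+1)}+\negl\qquad(t\ge s_n-1).
\end{equation}
This implies \eqref{eq:hell}.

\paragraph{Proof of \eqref{eq:sup}.}
Let $0<s\le\tau$. Compare the value of $\delta_{t+s}\ge0$ at a point with its average over a disc of radius $c\sqrt s$, and apply Proposition~\ref{prop:path}(c) from time $t+s/2$. For a small enough constant $c$ we obtain, on $G$,
\[
\|\delta_{t+s}\|_\infty\le\frac14\|\delta_{t+s/2}\|_\infty+\frac Cs\int_{\bbT_\ell}\delta_{t+s}.
\]
Thus the finite quantity $D=\sup_{s\le\tau}s\,\bbE[\one_G\|\delta_{t+s}\|_\infty]$ satisfies $D\le D/2+C\ell^2m_\ell^*(t)$. Taking $s=\tau$ gives \eqref{eq:sup}.

\paragraph{Proof of \eqref{eq:mag}.}
On $G$ we have $\ell^{-2}|\langle X^\pm_t,1\rangle|\le n^C$. Let $\psi(\varphi)$ be $\ell^{-2}\langle\varphi,1\rangle$ truncated at $\pm n^C$. The laws of $X_t^\pm$ are mixtures of the kernels $P^\ell_{t-1}(x,\cdot)$, so
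\[
m_\ell(t)\le\bbE\big[\psi(X_t^+)-\psi(X_t^-)\big]+\negl\le2n^C\bar d_\ell(t-1)+\negl .
\]
The upper bound now follows from \eqref{eq:hell2}.

For the lower bound, we first show that $e^{-\lambda_\ell t}\le\bar d_\ell(t)$. Since $\bar d_\ell$ is submultiplicative, the operator $P^\ell_{kt}-\pi_\ell$ has norm at most $2\bar d_\ell(t)^k$ on $L^\infty(\pi_\ell)$. By symmetry the same bound holds on $L^1$, and by interpolation on $L^2$. Hence $e^{-\lambda_\ell kt}\le2\bar d_\ell(t)^k$, and we let $k\to\infty$.

Now run solutions from $x$ and $x'$ with the same noise, and merge them from time $t_0=t+\tau$. Take $u=0$ if $\cN$ has exceeded $n^{3p}$ before $t_0$. Otherwise $w=v'_{t_0}-v_{t_0}$ satisfies $\|w\|_\infty\le\|\delta_{t_0}\|_\infty\le n^C$. By Proposition~\ref{prop:merge}(a,c),
\[
\TV\big(P^\ell_{t+2\tau}(x,\cdot),P^\ell_{t+2\tau}(x',\cdot)\big)\le\bbP(G^c)+\TV(\bbP,\bbQ).
\]
Conditionally on $\cF_{t_0}$, Pinsker's inequality and Proposition~\ref{prop:merge}(b) bound the distance between $\bbP$ and $\bbQ$ by $C\ell\tau^{-1/2}\|w\|_\infty$. Taking expectations and using \eqref{eq:sup},
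\[
e^{-\lambda_\ell(t+1)}\le\bar d_\ell(t+2\tau)\le n^Cm_\ell^*(t)+\negl .
\]
This completes the proof of Proposition~\ref{prop:small}. \hfill$\square$

\paragraph{Proof of Proposition~\ref{prop:gap}.}
By translation invariance, $m_L(t)=\bbE[\one_{G_L}\langle\delta_t,\chi_0\rangle]$. Couple $\bbT_L$ with its box torus of side $\ell$ at $0$. On both good events, the envelopes agree on the support of $\chi_0$ up to $\exp(-n^5)$, by Proposition~\ref{prop:path}(d). On its own good event each envelope is bounded by $n^C$. This proves \eqref{eq:mlocal}.

Next we show the crude bound
\begin{equation}\label{eq:crude}
\lambda_L\le(\log L)^C .
\end{equation}
Take $n=\lceil\log L\rceil$ and a smooth function $\psi$ supported in $Q_0$ with $\|\psi\|_{L^2}=1$. The test function $\langle\cdot,\psi\rangle$ gives $\lambda_L\le1/\mathrm{Var}_{\pi_L}\langle\varphi,\psi\rangle$. For the stationary solution, $\langle X_t,\psi\rangle$ is $\sqrt2$ times a Brownian motion plus the integral of
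\[
\langle Z+v,\Delta\psi\rangle+\langle\zeta+F(t,v),\psi\rangle .
\]
On $G_L$ this integrand is at most $n^{C_0}$ in absolute value for $t\in[1,2]$, by Proposition~\ref{prop:path}(a). With $\varepsilon=n^{-2C_0-2}$, the increment over $[1,1+\varepsilon]$ therefore exceeds $\sqrt\varepsilon/2$ in absolute value with probability at least $1/2$. By stationarity, $4\,\mathrm{Var}_{\pi_L}\langle\varphi,\psi\rangle\ge\varepsilon/8$, which proves \eqref{eq:crude}.

Finally, let $L$ be large and $L\le L'\le L^2$. Let $n$ be the largest integer with $10n^{2q+12}\le L$. Proposition~\ref{prop:small} applies to both tori with a fixed $A$, and $\lambda_L,\lambda_{L'}\le n$ by \eqref{eq:crude}. Combining \eqref{eq:mag} and \eqref{eq:mlocal} at $t=n^2$,
\[
e^{-\lambda_L(n^2+1)}\le n^Ce^{-\lambda_{L'}(n^2-s_n)}+\negl .
\]
The left side is at least $e^{-2n^3}$, so it absorbs the negligible term. Taking logarithms gives $\lambda_{L'}\le\lambda_L+C(\log n)/n$. The same holds with $L$ and $L'$ exchanged. Summing these bounds along the sides $L,L^2,L^4,\dots$ shows that $\lambda_L$ converges to a finite limit, at the stated rate. In particular, $|\lambda_L-\lambda|\le CL^{-c}$. \hfill$\square$

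\section{Proof of Proposition~\ref{prop:thin}}\label{app:thin}

All probabilities are conditional on $\cF_{t_1}$. Let $V=(Z+v^f)_{t_1+\tau}$. This random variable does not depend on $w$; only the measure under which we observe it will.

\paragraph{The exact shift.}
Let $u=u[f,w']$, with associated measure $\bbQ$. By Proposition~\ref{prop:merge}(b), $|u|\le C\eta/\tau\le1$. By parts (a), (c) and (d) of that proposition, the $\bbQ$-law of $V$ is within $\bbP(G_L^c\mid\cF_{t_1})$ of $P^L_\tau(Z_{t_1}+f+w',\cdot)$ in total variation.

\paragraph{Localizing the shift.}
Define $\hat u$ square by square:
\[
\hat u=u\big[f,\ w\one_{N_R(\{z\})}\big]\qquad\text{on }[t_1,t_1+\tau]\times Q_z .
\]
Proposition~\ref{prop:merge}(b) with the weight $\rho_z$ gives $|u-\hat u|\le C\tau^{-1}(e^{-n^4}+e^{-R})$ everywhere. Let $\hat\bbQ$ be the Girsanov measure of $\hat u$. The relative entropy of $\bbQ$ with respect to $\hat\bbQ$ is $\frac14\bbE_\bbQ\iint|u-\hat u|^2$, so $\TV(\bbQ,\hat\bbQ)\le\negl$.

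The density of $\hat\bbQ$ is $\prod_z\Lambda_z(t_1+\tau)$, where
\[
\Lambda_z=\exp\big(M_z-\tfrac12\langle M_z\rangle\big),\qquad
M_z(t)=-\frac1{\sqrt2}\int_{t_1}^t\!\int_{Q_z}\hat u\,\dd\xi .
\]
The martingales $M_z$ have zero cross-variations, and $\langle M_z\rangle\le C\eta^2/\tau\le C\theta^2n^{-6}$. Each $\Lambda_z$ may depend on the noise on the whole torus, but it depends on $w$ only through its restriction to $N_R(\{z\})$.

\paragraph{Stopping.}
Let $\bar\Lambda_z$ be $\Lambda_z$ stopped when it first reaches $1-\theta$, and let $\bar\bbQ=\prod_z\bar\Lambda_z(t_1+\tau)\,\bbP$. Under $\hat\bbQ$, the process $\log\Lambda_z$ is the sum of $\frac12\langle M_z\rangle\ge0$ and of a martingale with bracket $\langle M_z\rangle$. By the exponential martingale inequality, it reaches $\log(1-\theta)\le-\theta$ with probability at most $\exp(-cn^6)$. The measures $\hat\bbQ$ and $\bar\bbQ$ agree on the event that no factor is stopped. A union bound over $z$ gives $\TV(\hat\bbQ,\bar\bbQ)\le\negl$.

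\paragraph{Thinning.}
For $S\subset\bbZ_L^2$ put
\[
\Lambda^S=\prod_{z\in S}\Big(1+\frac{\bar\Lambda_z-1}{\theta}\Big).
\]
Each factor is non-negative, because $\bar\Lambda_z\ge1-\theta$. The factors are martingales started from $1$, with zero cross-variations and finite moments of all orders. Hence $\Lambda^S(t_1+\tau)$ is a probability density. Define $\cK(f,S,w)$ as the law of $V$ under $\Lambda^S(t_1+\tau)\,\bbP$.

Property (a) holds by construction, since the coefficients after time $t_1$ involve the past noise only on $[t_1-1,t_1]$. If $S$ is $\theta$-random, then for every realization of the noise
\[
\bbE_S\Lambda^S=\prod_z\Big(1-\theta+\theta\Big(1+\frac{\bar\Lambda_z-1}\theta\Big)\Big)=\prod_z\bar\Lambda_z .
\]
So $\bbE_S\cK(f,S,w)$ is the $\bar\bbQ$-law of $V$. The three preceding estimates give (b). \hfill$\square$

\section{Proof of main result: Theorem~\ref{thm:main}}\label{app:main}

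The statement on $\lambda_L$ is contained in Proposition~\ref{prop:gap}. Let $n=\lceil\log L\rceil$, $r=10R$ and $\ell=10rn$. Let $G$ be the intersection of $G_L$ with the good events of all box tori of sides $r$ and $\ell$. Then $\bbP(G^c)\le\negl$. By Proposition~\ref{prop:gap}, for $t\le Cn$ the numbers $e^{-\lambda_rt}$ and $e^{-\lambda_\ell t}$ are within a factor $n^C$ of $e^{-\lambda t}$.

\subsection{Upper bound}

Fix $x,x'\in E_L$ and $s_n+2\le t\le Cn$. Put $t_1=t+s$, where $s=C_1\log n$ is chosen below. We describe the construction for the solution $Z+v$ started from $x$. It is repeated for $x'$ with the same noise and the same auxiliary randomness.

\paragraph{Step 1: the sparse set.}
In this subsection, the envelopes are started from $\pm B_1$ at time $t+1$. They are functions of the noise after time $t$. Let $S_1$ be the set of $z$ such that, on the box torus of side $r$ at $z$, we have $\|\delta_{t_1}\|_\infty>\eta$. By stationarity in time, \eqref{eq:mag}, \eqref{eq:sup} and Markov's inequality,
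\[
\bbP(z\in S_1)\le\eta^{-1}n^Ce^{-\alpha(s-s_n-1)}+\negl\le\theta
\]
if $C_1$ is large. On $G$, Proposition~\ref{prop:path} gives
\begin{equation}\label{eq:close}
0\le v_{t_1}-v^-_{t_1}\le\eta+\exp(-n^5)\qquad\text{on }Q_z,\ \text{for every }z\notin S_1 .
\end{equation}

Let $S_2$ be an independent $\theta$-random set, and $S=S_1\cup S_2$. Join two points of $S$ if their distance is at most $r$, and call the connected components \emph{clusters}. Let $\Omega_0$ be the event that all clusters have diameter at most $2rn$.

If $\Omega_0$ fails, there are points $z_0,z_1,\dots,z_n\in S$ with $(2j-1)r<\dist(z_0,z_j)\le2jr$ for $1\le j\le n$. The points $z_1,\dots,z_n$ are at mutual distances greater than $r$, so the events $\{z_j\in S\}$ are independent. Therefore
\begin{equation}\label{eq:clusters}
\bbP(\Omega_0^c)\le L^2(4rn+1)^{2n}(2\theta)^n\le e^{2n}(50/n)^n=o(1).
\end{equation}

\paragraph{Step 2: rounding.}
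Let $h=1/\lceil\exp(3n^4)\rceil$, and let $U$ be an independent uniform variable on $[0,h)$. Divide the unit squares into cells of side $h$. For a continuous function $\phi$, let $\hat\phi$ be constant on each cell, equal to the value of $\phi$ at the center rounded down to $U+h\bbZ$. On $G$, Proposition~\ref{prop:path}(a) gives
\[
\|\hat v_{t_1}-v_{t_1}\|_\infty\le h+n^Ch^{1/2}\le\exp(-n^4).
\]
Moreover, suppose two functions independent of $U$ differ by at most $\exp(-n^5)$ on a union of unit squares. Then their roundings coincide there, except with probability at most $L^2h^{-3}\exp(-n^5)\le\negl$.

\paragraph{Step 3: reduction to the sparse set.}
Let $\cG$ be generated by $\cF_1$, the noise on $(t,t_1]$, $S_2$ and $U$. The set $S$ is $\cG$-measurable, and the noise on $(1,t]$ is independent of $\cG$. Define
\[
f=\begin{cases}\hat v_{t_1}&\text{on }Q_z,\ z\in S_1,\\ v^-_{t_1}&\text{elsewhere,}\end{cases}
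\qquad w=\hat v_{t_1}-f,\qquad w'=v_{t_1}-f .
\]
On $G$ we have $\|f\|_\infty\le4B_1$, $\|w'-w\|_\infty\le\exp(-n^4)$ and, by \eqref{eq:close}, $\|w\|_\infty\le2\eta$. Truncate $f$ and $w$ pointwise at the levels $4B_1$ and $2\eta$, so that $\cK(f,S_2,w)$ is always defined.

The set $S_2$ is independent of $\cF_{t_1}$ and $U$, hence of $f$ and $w$. By the Markov property and Proposition~\ref{prop:thin}(b),
\[
\TV\big(P^L_{t_1+\tau}(x,\cdot),\ \bbE\,\cK(f,S_2,w)\big)\le\negl .
\]
By Proposition~\ref{prop:thin}(a), $\cK(f,S_2,w)$ is a function of $\cG$ and of the restriction of $\hat v_{t_1}$ to $N_R(S)$. This function is the same for $x$ and $x'$. Let $\mu_x$ be the conditional law of that restriction given $\cG$. Using \eqref{eq:clusters},
\begin{equation}\label{eq:reduce}
\TV\big(P^L_{t_1+\tau}(x,\cdot),P^L_{t_1+\tau}(x',\cdot)\big)\le o(1)+\bbE\big[\one_{\Omega_0}\TV(\mu_x,\mu_{x'})\big].
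\end{equation}

\paragraph{Step 4: comparison with a product measure.}
Work on $\Omega_0$. For each cluster $J$ we introduce two auxiliary solutions, both started at time $1$.
\begin{itemize}
\item The \emph{truncated solution} solves \eqref{eq:v} on $\bbT_L$ from $v_1$, with $g_k$ replaced by $\psi_Jg_k$, where $\psi_J=\sum_{\dist(z,J)\le3R}\chi_z$.
\item The \emph{box solution} solves \eqref{eq:v} on the box torus of side $\ell$ at the first point of $J$, in a fixed ordering. It starts from the restriction of $v_1$ to the box. This box contains $N_{3R}(J)$.
\end{itemize}
Let $Y_J$, $Y_J^{\rm tr}$ and $Y_J^{\rm box}$ be the rounded values at time $t_1$ of the true, truncated and box solutions, restricted to $N_R(J)$. By Proposition~\ref{prop:path}(d) and Step~2, the three coincide for all clusters and both initial conditions, outside an event $\mathcal B\subset\Omega_0$ of negligible probability. Put $\varepsilon=\bbP(\mathcal B\mid\cG)$.

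Given $\cG$, the variables $Y_J^{\rm tr}$ are independent. Indeed, $Y_J^{\rm tr}$ involves the noise on $(1,t]$ only within distance $3R+2$ of $J$, and distinct clusters are more than $10R$ apart. Let $\mu_{x,J}$ be the conditional law of $Y_J^{\rm box}$. It is within $\varepsilon$ of the conditional law of $Y_J^{\rm tr}$, and there are at most $L^2$ clusters. Hence
\begin{equation}\label{eq:product}
\TV\Big(\mu_x,\bigotimes_J\mu_{x,J}\Big)\le(1+L^2)\varepsilon,
\end{equation}
and similarly for $x'$.

\paragraph{Step 5: relaxation in each box.}
Consider the full field $X^{\rm box}=Z^{\rm box}+v^{\rm box}$ of the box solution. Its value at time $1$ is $\cG$-measurable. Given $\cG$, the state $X_t^{\rm box}$ therefore has law $P^\ell_{t-1}(x_J,\cdot)$ for some $x_J\in E_\ell$. By (F2), and because $Z^{\rm box}_{t_1}$ depends only on the noise after time $t$, the variable $Y_J^{\rm box}$ is a function of $X_t^{\rm box}$ and $\cG$. This function is the same for $x$ and $x'$. By \eqref{eq:hell},
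\[
H(\mu_{x,J},\mu_{x',J})\le2\sup_{x''\in E_\ell}H\big(P^\ell_{t-1}(x'',\cdot),\pi_\ell\big)\le n^Ce^{-\lambda t}.
\]
Subadditivity of $H^2$ gives
\[
\TV\Big(\bigotimes_J\mu_{x,J},\bigotimes_J\mu_{x',J}\Big)\le L\,n^Ce^{-\lambda t}.
\]
Combining this with \eqref{eq:reduce} and \eqref{eq:product} proves \eqref{eq:scheme}, in the form
\[
d_L(t+s+\tau)\le\bar d_L(t+s+\tau)\le o(1)+L\,n^Ce^{-\lambda t}.
\]
All estimates are uniform in $x$ and $x'$. The right side tends to $0$ for $t=\lambda^{-1}\log L+C_2\log n$ with $C_2$ large. Since $s+\tau=O(\log n)$, the upper bound follows.

\subsection{Lower bound}

We return to the envelopes started at time $1$, and use the statistic $\langle X,1\rangle$. Fix $t\in[1,T]$. Let $W_z^\pm$ be the value of $\langle X_t^\pm,\chi_z\rangle$ computed on the box torus of side $r$ at $z$. We truncate it at a level $n^C$ which is not reached on $G$.

By Proposition~\ref{prop:path}(d), on $G$ the sum $\sum_zW_z^\pm$ differs from $\langle X^\pm_t,1\rangle$ by a negligible amount. The variables $W_z^\pm$ are bounded by $n^C$, and two of them are independent when their indices are more than $r$ apart. Put $M^\pm(t)=\sum_z\bbE W_z^\pm$. Chebyshev's inequality gives a constant $C_3$ such that, uniformly in $t$,
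\begin{equation}\label{eq:conc}
\bbP\big(|\langle X_t^\pm,1\rangle-M^\pm(t)|>Ln^{C_3}\big)=o(1).
\end{equation}
Moreover,
\begin{equation}\label{eq:means}
\big|M^+(t)-M^-(t)-L^2m_r(t)\big|\le\negl .
\end{equation}

First take $t=n^2$. By \eqref{eq:mag} and \eqref{eq:means}, $|M^+(n^2)-M^-(n^2)|\le1$. On $G$ the stationary solution lies between the envelopes. Hence \eqref{eq:conc} shows that, with $M_0=M^+(n^2)$,
\begin{equation}\label{eq:stat}
\pi_L\big(|\langle\varphi,1\rangle-M_0|\le2Ln^{C_3}\big)\to1 .
\end{equation}

Now take $t=\lambda^{-1}\log L-C_4\log n$. By the lower bound in \eqref{eq:mag},
\[
m_r^*(t)\ge n^{-C}e^{-\lambda t}=n^{\lambda C_4-C}/L .
\]
If $C_4$ is large, \eqref{eq:means} gives a time $t'\in[t,t+\tau]$ with $M^+(t')-M^-(t')\ge8Ln^{C_3}$. At least one of the numbers $M^\pm(t')$ is then at distance at least $4Ln^{C_3}$ from $M_0$. By \eqref{eq:conc} and \eqref{eq:stat}, the law of the corresponding envelope $X^\pm_{t'}$ is at total variation distance $1-o(1)$ from $\pi_L$.

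This law is a mixture of the kernels $P^L_{t'-1}(x,\cdot)$. By convexity of the total variation distance,
\[
d_L(t-1)\ge d_L(t'-1)\ge1-o(1).
\]
This proves the lower bound and completes the proof of Theorem~\ref{thm:main}. \hfill$\square$

\end{document}
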